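\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\def\Gb{\overline{G}}

\title{The Novikov and Farrell--Jones Conjectures for Asymptotically CAT(0) Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract} \noindent We prove that every asymptotically CAT(0) group has a $\gamma$-element and so satisfies the Novikov conjecture. Under a summability condition on the error in the CAT(0) inequality we also prove the Farrell--Jones conjecture; this covers all colourable hierarchically hyperbolic groups. \end{abstract}

\section{Introduction}

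Non-positive curvature is one of the main sources of rigidity in topology. Kasparov and Skandalis proved the Novikov conjecture for bolic groups, which include hyperbolic and CAT(0) groups \cite{KS2}. Bartels, L\"uck and Wegner proved the Farrell--Jones conjecture for CAT(0) groups \cite{BL,W}, and Kasprowski and R\"uping extended the method to certain convex bicombings \cite{KR2}. These arguments need a convexity inequality which is exact, or whose error is bounded.

In \cite{Kar}, Kar introduced the groups acting geometrically on a geodesic space whose asymptotic cones are all CAT(0). Theorem A of that paper characterizes these spaces: triangles in a ball of radius $r$ satisfy the CAT(0) inequality up to an error $f(r)=o(r)$. The paper closes by proposing the Novikov conjecture for such groups. Varisco and Zaremsky showed that they have finite models for $\underline{E}G$, and asked about the Novikov, Borel, Baum--Connes and Farrell--Jones conjectures \cite{VZ}. Durham, Minsky and Sisto gave asymptotically CAT(0) metrics to all colourable hierarchically hyperbolic groups, and proved the Farrell--Jones conjecture for the `decomposable' ones \cite{DMS}.

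We work with the following form of the definition.

\begin{definition} An asymptotically CAT(0) metric on a group $G$ is a left invariant metric with finite balls, all of whose asymptotic cones are CAT(0). A group carrying such a metric is called asymptotically CAT(0). \end{definition}

This includes Kar's groups. If $G$ acts geometrically on $X$ and $x\in X$, put $d(g,h)=d_X(gx,hx)+1$ for $g\neq h$; then $(G,d)$ and $X$ have the same cones.

The difficulty in using Kar's characterization is that the error depends on the size of the whole triangle. If $x$ is very far from $y$, it says nothing about the point at distance $r$ from $y$ on a geodesic to $x$, because $f(d(x,y))$ may exceed $r$. Our first result replaces that point by one whose error is small compared with $r$, however far away $x$ is.

\medskip

\noindent \textbf{Theorem A.} \textit{(Theorem \ref{retract}) Let $G$ be asymptotically CAT(0), let $\delta>0$ and $0<\theta<1$. For all large $r$ there is an equivariant family of coarse retractions $\pi_y$ of $G$ onto the balls $B(y,r)$ such that, for $d(x,y)\geq r$, the point $\pi_y(x)$ moves by at most $\delta r$ when $x$ moves by $c\,r^{1-\theta}d(x,y)^\theta$. Here $c>0$ does not depend on $r$.}

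\medskip

This is enough to settle the problem on the Novikov conjecture, with no further hypothesis.

\medskip

\noindent \textbf{Theorem B.} \textit{(Theorem \ref{novikov}) Every asymptotically CAT(0) group has a $\gamma$-element. Hence its Baum--Connes assembly map is split injective for all coefficients, and it satisfies the Novikov conjecture.}

\medskip

No assumption is made on asymptotic dimension or coarse embeddability. For general finitely generated groups, a counterexample to injectivity has recently been announced \cite{OAI}.

For the Farrell--Jones conjecture we need the metric to be \emph{tame} (Definition \ref{tame}). This means that two rough geodesics satisfy the usual convexity inequality at time $t$ up to an error sublinear in $t$.

\medskip

\noindent \textbf{Theorem C.} \textit{(Theorem \ref{fj}) A group with a tame asymptotically CAT(0) metric satisfies the $K$- and $L$-theoretic Farrell--Jones conjectures, with coefficients and with finite wreath products.}

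\medskip

\noindent \textbf{Theorem D.} \textit{(Corollary \ref{examples}) The conclusion of Theorem C holds for every colourable hierarchically hyperbolic group. It also holds for every group acting geometrically on a geodesic space whose balls of radius $r$ are $f(r)$-CAT(0), with $f$ non-decreasing and $\int_1^\infty f(r)r^{-2}\,dr<\infty$.}

\medskip

Thus the decomposability hypothesis of \cite{DMS} can be dropped, and errors as large as $r/(\log r)^{1+\epsilon}$ are allowed. By \cite{BL}, the Borel conjecture follows for closed aspherical manifolds of dimension at least five with these fundamental groups. We have not been able to remove tameness from Theorem C; Section \ref{questions} explains where it is needed.

\section{Asymptotic Cones and Convexity}\label{convex}

\noindent \textbf{Notation.} Throughout, $d$ is an asymptotically CAT(0) metric on $G$, balls are closed, and $t_+=\max\{t,0\}$. Points chosen as functions of ordered tuples in $G$ are chosen equivariantly, which is possible because $G$ acts freely on tuples. An error $o(r)$ or $o(r^2)$ is uniform over all configurations of diameter at most $r$ and all values of the parameters.

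For $t\in[0,1]$ let $m_t(x,y)$ minimize $(1-t)d(x,\cdot)^2+t\,d(y,\cdot)^2$ on $G$. For $s\geq 0$ put $[x,y]_s=m_t(x,y)$, where $t=\min\{1,s/d(x,y)\}$, and $t=1$ if $x=y$. In particular $[x,y]_s=y$ for $s\geq d(x,y)$.

\begin{lemma}\label{basic} For points $x,y,x',y',z$ in a set of diameter at most $r$,
\begin{align}
d(x,[x,y]_s)&=\min\{s,d(x,y)\}+o(r),\label{radius}\\
d(z,m_t(x,y))^2&\leq(1-t)d(z,x)^2+t\,d(z,y)^2-t(1-t)d(x,y)^2+o(r^2),\label{cn}\\
d([x,y]_s,[x',y']_{s'})&\leq 2d(x,x')+2t\,d(y,y')+|s-s'|+o(r).\label{radial}
\end{align}
In (\ref{radial}), $t$ is the parameter used to define $[x,y]_s$.
\end{lemma}

\begin{proof} The point $m_t(x,y)$ is within $d(x,y)$ of $x$ or of $y$. In an asymptotic cone, a limit of such points minimizes the limiting function, so it is the point dividing the limiting geodesic in the limiting ratio. In a CAT(0) space, (\ref{radius}), (\ref{cn}) and
\[d(m_t(x,y),m_{t'}(x',y'))\leq d(x,x')+t\,d(y,y')+|t-t'|\,d(x',y')\]
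hold without error. So they hold in $G$ up to the stated errors, since a sequence of counterexamples would give a counterexample in a cone. For the parameters $t,t'$ belonging to $s,s'$, a check of the cases $s\leq d(x,y)$ and $s>d(x,y)$ gives
\[|t-t'|\,d(x',y')\leq|s-s'|+t\,|d(x,y)-d(x',y')|,\]
and (\ref{radial}) follows. \end{proof}

\begin{lemma}\label{min} Let $F$ be obtained by finitely many maxima and averages from functions $d(\cdot,a)^2+\mathrm{const}$, and let $z_0$ minimize $F$. If $z_0$, $z$ and the points $a$ lie in a set of diameter at most $r$, then
\[\tfrac34\, d(z_0,z)^2\leq F(z)-F(z_0)+o(r^2).\]
\end{lemma}

\begin{proof} Inequality (\ref{cn}) passes to maxima and averages. Hence
$F(z_0)\leq F(m_{1/4}(z_0,z))\leq\frac34F(z_0)+\frac14F(z)-\frac3{16}d(z_0,z)^2+o(r^2)$. \end{proof}

Let $P_\infty$ be the full simplicial complex on $G$, whose points are the finitely supported probability measures. It is a model for $\underline{E}G$. The Rips complex $P_r$ consists of the measures whose support has diameter at most $r$. The next lemma uses circumcentres, as in Kar's work on finite subgroups. It recovers the theorem of \cite{VZ}, but what we need is the linear bound.

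\begin{lemma}\label{rho} For some $D$ there is a continuous equivariant retraction $\rho:P_\infty\to P_D$ such that $\supp\rho(\mu)$ lies within $10\diam\supp\mu$ of $\supp\mu$. In particular, $P_D$ is a model for $\underline{E}G$. \end{lemma}

\begin{proof} For finite $\sigma\subset G$ let $C(\sigma)$ be the set of minimizers of $R_\sigma=\max_{a\in\sigma}d(\cdot,a)^2$. It lies within $\diam\sigma$ of $\sigma$. Let $\tau$ have diameter $r$ and let $c'\in C(\tau)$. Lemma \ref{min}, with $z$ a point of $\tau$ farthest from $c'$, gives $R_\tau(c')\leq\frac47r^2+o(r^2)$. If $\sigma\subset\tau$ and $c\in C(\sigma)$, it also gives
\[d(c,c')^2\leq\tfrac43R_\sigma(c')+o(r^2)\leq\tfrac{16}{21}r^2+o(r^2).\]
So there is $D$ such that, if $r>D$, then $c'$ is within $0.9r$ of every point of $\tau$ and of every such $c$.

Define $S:P_\infty\to P_\infty$ linearly on the barycentric subdivision. The barycentre of $\sigma$ is fixed if $\diam\sigma\leq D$, and otherwise goes to the uniform measure on $C(\sigma)$. Then $S$ is the identity on $P_D$, it maps $P_r$ into $P_{\max\{D,0.9r\}}$, and it moves the support of a point of $P_r$ by at most $r$. The iterates of $S$ are eventually constant on each simplex, and their limit is $\rho$. \end{proof}

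From now on $P=P_D$. For $x,y\in P$ put $d(x,y)=\sum_{a,b} x(a)y(b)d(a,b)$. Since $G$ acts properly and cocompactly on $P_r$, the map $\rho$ is uniformly continuous on $P_r$ for the $\ell^1$-norm.

\section{Retractions onto Balls}\label{retractions}

We move $x$ towards $y$ one scale at a time. Before each move we halve the accumulated error several times over, by passing to an averaged circumcentre. This costs a fixed factor $L$ in the range of $x$ that is controlled, while each move changes the scale by a much larger factor $M$.

\begin{theorem}\label{retract} Let $0<\delta,\theta<1$. There are $c,r_1>0$ such that for every $r\geq r_1$ there are maps $\pi_y:G\to G$, $y\in G$, with $\pi_{gy}(gx)=g\pi_y(x)$ and the following properties.
\begin{enumerate}
\item[(i)] If $d(x,y)\leq r$ then $\pi_y(x)=x$. Otherwise $|d(y,\pi_y(x))-r|\leq\delta r$.
\item[(ii)] If $d(y,y')\leq cr$ and $d(x,x')\leq cr\max\{1,d(x,y)/r\}^\theta$, then $d(\pi_y(x),\pi_{y'}(x'))\leq\delta r$.
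\end{enumerate}
\end{theorem}

\begin{proof} Put $\epsilon=\delta/20$, $c=\epsilon/10$, $n=5000$, $L=8n$ and $a=c/(2n)$, and choose $M$ with $M^{1-\theta}\geq L$. For a pair $p=(y,x)$ write $\ell(p)=d(y,x)$ and $r_j(p)=M^{-j}\ell(p)$. Let
\[N_j(p,\beta)=\{(y',x'):\ d(y,y')\leq\beta M^{-j}\ell(p),\ \ d(x,x')\leq\beta L^{-j}\ell(p)\}.\]
If $q\in N_j(p,\beta)$ then $|\ell(q)-\ell(p)|\leq2\beta\ell(p)$. Let $\mathcal D_j=\{p:r_j(p)\geq r_*\}$, where $r_*$ is large enough to absorb the errors below. It depends on $\epsilon$ and $M$, but not on $j$.

We construct equivariant maps $\phi_j:\mathcal D_j\to G$ such that
\begin{align*}
&(A_j)&&|d(y,\phi_jp)-r_j(p)|\leq\epsilon r_j(p),\\
&(B_j)&&d(\phi_jp,\phi_jq)\leq\epsilon r_j(p)\quad\text{for }q\in N_j(p,c)\cap\mathcal D_j,\\
&(C_j)&&d(\phi_{j+1}p,[y,\phi_jp]_s)\leq5\epsilon s\quad\text{for }p\in\mathcal D_{j+1}\text{ and }s=r_{j+1}(p).
\end{align*}
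Start with $\phi_0(y,x)=x$, which is defined for all pairs.

\medskip

\noindent \textbf{The inductive step.} Let $p\in\mathcal D_{j+1}$, $R=r_j(p)$ and $s=R/M$. Then $N_j(p,c)\subset\mathcal D_j$. For $0\leq i\leq n+1$ put
\[f^p_i(z)=\max_{q\in N_j(p,ia)}d(z,\phi_jq)^2,\qquad F^p=\frac1n\sum_{i=1}^nf_i^p,\]
and let $\psi p$ minimize $F^p$. By $(B_j)$,
\[d(\psi p,\phi_jp)^2\leq F^p(\psi p)\leq F^p(\phi_jp)\leq\epsilon^2R^2.\]
Define $\phi_{j+1}p=[y,\psi p]_s$. The parameter $t$ of this point is at most $2/M$, so $(A_{j+1})$ follows from (\ref{radius}) and $(C_j)$ follows from (\ref{radial}).

Let $p'\in N_{j+1}(p,c)\cap\mathcal D_{j+1}$. Then $p'\in N_j(p,a/4)$, and therefore
\[N_j(p,(i-1)a)\subset N_j(p',ia)\subset N_j(p,(i+1)a)\qquad(1\leq i\leq n).\]
So $f^p_{i-1}\leq f^{p'}_i\leq f^p_{i+1}$, and summing gives $|F^p-F^{p'}|\leq f^p_{n+1}/n$. Both $\psi p$ and $\psi p'$ are within $3\epsilon R$ of $\phi_jp$, so $f^p_{n+1}\leq16\epsilon^2R^2$ at these two points. As $\psi p'$ minimizes $F^{p'}$, we get $F^p(\psi p')-F^p(\psi p)\leq32\epsilon^2R^2/n$. Lemma \ref{min} now gives $d(\psi p,\psi p')\leq\epsilon R/10$. By (\ref{radial}),
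\[d(\phi_{j+1}p,\phi_{j+1}p')\leq2cs+\frac4M\cdot\frac{\epsilon R}{10}+2cs+o(R)=0.8\,\epsilon s+o(R),\]
which proves $(B_{j+1})$.

\medskip

\noindent \textbf{The retraction.} Let $r\geq r_1=2r_*$. Let $j(p)$ be the largest $j$ with $r_j(p)\geq r$, or $0$ if there is none, and put
\[\pi_y(x)=[y,\phi_{j(p)}p]_r.\]
Property (i) follows from $(A_j)$ and (\ref{radius}). Let $p=(y,x)$ and $p'=(y',x')$ be as in (ii). If $\ell(p)\leq r$, then $j(p)=j(p')=0$ and (\ref{radial}) applies directly.

Suppose $\ell(p)>r$ and put $j=j(p)$. Since $L^j\leq M^{j(1-\theta)}\leq(\ell(p)/r)^{1-\theta}$, we have $p'\in N_j(p,c)$. Hence $|j(p')-j|\leq1$. Let $i=\min\{j,j(p')\}$. By $(A_i)$, $(B_i)$ and (\ref{radial}),
\[d([y,\phi_ip]_r,[y',\phi_ip']_r)\leq5\epsilon r.\]
This finishes the proof if $j(p')=j$. Otherwise let $q=(v,w)$ be the one of $p,p'$ with $j(q)=i+1$. Then $s=r_{i+1}(q)$ lies in $[r,(1+\epsilon)r]$. By $(A_{i+1})$, $(C_i)$ and (\ref{radial}), the successive distances between
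\[\pi_v(w),\quad\phi_{i+1}q,\quad[v,\phi_iq]_s,\quad[v,\phi_iq]_r\]
are at most $3\epsilon r$, $6\epsilon r$ and $\epsilon r$, up to $o(r)$. The total is less than $20\epsilon r=\delta r$. \end{proof}

\begin{corollary}\label{slow} For every $r_0$ there is a continuous equivariant map $h:P\times P\to P$ such that
\begin{enumerate}
\item[(a)] $h(x,y)=x$ if $d(x,y)\leq r_0$, and $d(h(x,y),y)\geq r_0$ otherwise;
\item[(b)] $d(h(x,y),y)$ is bounded;
\item[(c)] for compact $K\subset P$, $\ \sup_{x,x'\in K}\|h(x,y)-h(x',y)\|_1\to0$ as $y\to\infty$.
\end{enumerate}
\end{corollary}

\begin{proof} Apply Theorem \ref{retract} with $\delta=10^{-3}$, $\theta=1/2$, and $r$ so large that $r\geq8r_0$ and $D\leq\min\{c,\delta\}r$. For $x,y\in G$ put $s(x,y)=cr\max\{1,d(x,y)/r\}^{1/2}$ and
\[w_{x,y}(z)=\max\big\{\big(1-d(x,x')/s(x,y)\big)_+:\ \pi_y(x')=z\big\},\]
with $\max\emptyset=0$. This function equals $1$ at $\pi_y(x)$ and is supported in $B(\pi_y(x),\delta r)$. For fixed $x_1,x_2$ we have $s(x_1,y)\to\infty$ and $s(x_1,y)/s(x_2,y)\to1$ as $y\to\infty$. The supports have bounded cardinality, so $\|w_{x_1,y}-w_{x_2,y}\|_1\to0$.

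Normalize $w_{x,y}$ to a probability measure $\nu(x,y)$ and extend $\nu$ bilinearly to $P\times P$. Let $\chi$ be a continuous function of $d(x,y)$ with values in $[0,1]$, equal to $1$ up to $r/4$ and to $0$ from $r/2$ on. Put
\[h(x,y)=\rho\big(\chi\, x+(1-\chi)\,\nu(x,y)\big).\]
For $a\in\supp x$ and $b\in\supp y$, the argument of $\rho$ is supported in $B(\pi_b(a),2\delta r)$. So $h(x,y)$ is supported in $B(\pi_b(a),42\delta r)$. This gives (b), and also $d(h(x,y),y)\geq r/8$ when $d(x,y)\geq r/4$. When $d(x,y)\leq r/4$ we have $h(x,y)=x$, so (a) holds. Finally (c) follows from the uniform continuity of $\rho$. \end{proof}

\section{The Novikov Conjecture}\label{sectnovikov}

A \emph{$\gamma$-element} for $G$ is a product $\eta\otimes_A\mathsf D$, where $A$ is a proper $G$-$C^*$-algebra, $\eta\in KK^G(\mathbb C,A)$ and $\mathsf D\in KK^G(A,\mathbb C)$, whose pull-back to $RKK^G(\underline EG;\mathbb C,\mathbb C)$ is $1$. Its existence implies that the Baum--Connes assembly map is split injective for all coefficients, and hence the Novikov conjecture \cite{KS2,Tu}. The use of slowly varying maps to produce $\eta$ goes back to \cite{CGM}, and our algebra $\mathcal S$ below is modelled on the stable Higson corona of Emerson and Meyer \cite{EM2}.

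We quote two facts about the proper cocompact simplicial $G$-complex $P$.

\medskip

\noindent \textbf{Duality} \cite{KS1,EM1}. There are a separable $G$-$C_0(P)$-algebra $A$ and classes $\mathsf D\in KK^G(A,\mathbb C)$ and $\Theta\in RKK^G(P;\mathbb C,A)$ with $\Theta\otimes_A\mathsf D=1$. (We suspend $A$ so that both classes have degree zero.)

\medskip

\noindent \textbf{The generalized Green--Julg theorem} \cite{KS2,EM3}. Let $H=\ell^2(G\times\mathbb N)$ and $B=A\otimes\mathcal K(H)$. Let $\mathcal A$ be the algebra of continuous equivariant maps $P\to B$; it is Morita equivalent to $(C_0(P)\otimes A)\rtimes G$. Then $K_0(\mathcal A)\cong RKK^G(P;\mathbb C,A)$. If $F$ is a matrix of multipliers of $\mathcal A$ which is unitary modulo $\mathcal A$, the isomorphism takes its index to the class of the equivariant family of operators $(F_x)_{x\in P}$.

\begin{theorem}\label{novikov} Every asymptotically CAT(0) group has a $\gamma$-element. \end{theorem}

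\begin{proof} Since $P$ is a model for $\underline EG$, it suffices to find $\eta\in KK^G(\mathbb C,A)$ whose pull-back to $P$ is $\Theta$.

Regard $B$ as the algebra of sections vanishing at infinity of a bundle $(B_y)_{y\in P}$. Then $\mathcal A$ consists of the continuous equivariant sections $a(x,y)\in B_y$ over $P\times P$ which tend to $0$ as $d(x,y)\to\infty$. Let $\mathcal S_0$ be the algebra of bounded continuous equivariant sections $b$ such that, for each compact $K\subset P$,
\[\sup_{x,x'\in K}\|b(x,y)-b(x',y)\|\to0\quad\text{as }y\to\infty.\]
Let $\mathcal M=M(B)^G$, viewed as multipliers that do not depend on $x$, and put $\mathcal S=\mathcal M+\mathcal S_0$. This is a unital $C^*$-algebra containing $\mathcal A$ as an ideal. As $H$ is equivariantly isomorphic to $H\oplus H\oplus\cdots$, the Eilenberg swindle gives $K_*(\mathcal M)=0$.

We claim that $K_0(\mathcal A)\to K_0(\mathcal S)$ is zero. Let $\mathcal A_{r_0}\subset\mathcal A$ consist of the sections vanishing where $d(x,y)\geq r_0$. The union of these algebras is dense, so it is enough to treat one of them. Take $h$ from Corollary \ref{slow}. For $s\in[0,1]$ and $a\in\mathcal A_{r_0}$ put
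\[k_s(x,y)=\rho\big((1-s)h(x,y)+sy\big),\qquad(k_s^*a)(x,y)=a(k_s(x,y),y).\]
By cocompactness, $a:P\to B$ is uniformly continuous. By (b), the argument of $\rho$ stays in a fixed Rips complex, where $\rho$ is uniformly continuous. Together with (c), this shows that $k_s^*$ is a point-norm continuous path of $*$-homomorphisms $\mathcal A_{r_0}\to\mathcal S_0$. By (a), $k_0^*$ is the inclusion. Since $(k_1^*a)(x,y)=a(y,y)$, the map $k_1^*$ factors through $\mathcal M$. This proves the claim.

It follows that the index map $K_1(\mathcal S/\mathcal A)\to K_0(\mathcal A)$ is onto. So $\Theta$ is represented by a matrix $F$ over $\mathcal S$ which is unitary modulo $\mathcal A$. Fix $x_0\in P$. The operator $F_{x_0}$ is unitary modulo $B$. By the definition of $\mathcal S$, the map $x\mapsto F_x-F_{x_0}$ is continuous with values in matrices over $B$. In particular $g(F_{x_0})-F_{x_0}=F_{gx_0}-F_{x_0}$ is compact for all $g\in G$, and $F_{x_0}$ defines a class $\eta\in KK^G(\mathbb C,A)$. Its pull-back is the constant family $F_{x_0}$, a compact perturbation of $(F_x)$, and so equals $\Theta$. \end{proof}

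\section{Tame Metrics and the Boundary}\label{boundary}

A \emph{system of rough geodesics} with constant $C$ is an equivariant family of maps $\gamma_{y,x}:[0,\infty)\to G$ with $\gamma_{y,x}(0)=y$, with $\gamma_{y,x}(t)=x$ for $t\geq d(y,x)$, and with
\[\big|d(\gamma_{y,x}(s),\gamma_{y,x}(t))-|s-t|\big|\leq C\qquad\text{for }s,t\leq d(y,x).\]
We call $d(y,x)$ the length of $\gamma_{y,x}$. For two members $\gamma,\gamma'$ of the system, write $\Delta(t)=d(\gamma(t),\gamma'(t))$.

\begin{definition}\label{tame} The metric $d$ is tame if there are a system of rough geodesics with constant $C$ and a non-decreasing function $\kappa(t)=o(t)$ such that any two members satisfy
\begin{equation}\label{T}\Delta(t)\leq C\Delta(0)+\frac ts\,\Delta(s)+\kappa(t)\end{equation}
whenever $0\leq t\leq s$ and $s>0$ is at most both lengths. \end{definition}

This is akin to the coarse convexity of Fukaya and Oguni \cite{FO}, with a sublinear error allowed.

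\begin{lemma}\label{dini} Let $f$ be non-decreasing with $\int_1^\infty f(r)r^{-2}dr<\infty$. Suppose a system of rough geodesics satisfies
\[\Delta(\lambda s)\leq(1-\lambda)\Delta(0)+\lambda\Delta(s)+f(\Delta(0)+s)\]
for $\lambda\in[0,1]$ and $s$ at most both lengths. Then $d$ is tame. \end{lemma}

\begin{proof} If $t\leq\max\{1,\Delta(0)\}$, then $\Delta(t)\leq3\Delta(0)+2C+2$. Otherwise put $s_0=t$ and $s_{i+1}=\min\{2s_i,s\}$, until $s$ is reached. The hypothesis gives
\[\frac{\Delta(s_i)-\Delta(0)}{s_i}\leq\frac{\Delta(s_{i+1})-\Delta(0)}{s_{i+1}}+\frac{f(3s_i)}{s_i}.\]
Summing, $\Delta(t)\leq\Delta(0)+\frac ts\Delta(s)+\sum_{i\geq0}2^{-i}f(3\cdot2^it)$. The last sum is non-decreasing in $t$, and is $o(t)$ by the condition on $f$. \end{proof}

In the rest of this section and in the next, $d$ is tame. The compactification below is of the kind built in \cite{FO,DMS}. Its dimension is bounded in \cite{DMS} under the assumption of finite Assouad--Nagata dimension. Lemma \ref{rho} lets us do without that assumption, by an argument similar to Moran's \cite{Mo}.

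\begin{proposition}\label{compactify} There is a compact metrizable finite-dimensional $G$-space $\Gb=G\sqcup\partial G$, in which $G$ is open and discrete, with the following properties.
\begin{enumerate}
\item[(a)] If $x_n\to\xi\in\partial G$ and $d(x_n,x_n')$ is bounded, then $x_n'\to\xi$.
\item[(b)] For each $t\in\mathbb N$ there is a continuous equivariant map $\mu_t:G\times\Gb\to P_\infty$ with $\supp\mu_t(y,\xi)\subset B(y,t+C+\kappa(t))$. For $x\in G$, the measure $\mu_t(y,x)$ is supported in $B(\gamma_{y,x}(t),\kappa(t))$, and is $\delta_x$ if $d(x,y)\leq t$.
\end{enumerate}
\end{proposition}

\begin{proof} Send $x\in G$ to the function $(y,t)\mapsto\gamma_{y,x}(t)$, a point of the compact $G$-space $\prod_{y\in G,\,t\in\mathbb N}B(y,t+C)$. Let $\widehat G$ be the closure of the image. Each $x$ is isolated in $\widehat G$, being the only point $\omega$ with $\omega(e,t)=x$ for a given $t>d(e,x)+C$. For $\omega,\omega'\in\widehat G\setminus G$, passing to the limit in (\ref{T}) gives
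\begin{equation}\label{b1}d(\omega(e,t),\omega'(e,t))\leq\tfrac ts\,d(\omega(e,s),\omega'(e,s))+\kappa(t)\qquad(t\leq s).\end{equation}
If $\omega,\omega'$ are limits of sequences at bounded distance, then taking $s$ in (\ref{T}) to be the shorter length gives
\begin{equation}\label{b2}d(\omega(y,t),\omega'(y',t))\leq C\,d(y,y')+\kappa(t).\end{equation}

Identify $\omega,\omega'\in\widehat G\setminus G$ when $d(\omega(e,t),\omega'(e,t))=o(t)$. By (\ref{b1}), this happens exactly when the distance is at most $\kappa(t)$ for all $t$, so the relation is closed. By (\ref{b2}) with $\omega=\omega'$, it is $G$-invariant. The quotient $\Gb$ is therefore a compact metrizable $G$-space, and (a) follows from (\ref{b2}).

Fix $t$. For $\xi\in\Gb$ let $S(\xi)=\{\omega(e,t):\omega\in\xi\}$, a set of diameter at most $\kappa(t)$, and choose $p_\xi\in S(\xi)$. The set $U_\xi=\{\xi':S(\xi')\subset S(\xi)\}$ is open and contains $\xi$. Take a partition of unity $(\lambda_\xi)$ subordinate to finitely many of these sets, and put $\mu_t(e,\cdot)=\sum\lambda_\xi\delta_{p_\xi}$. Redefine it to be $\delta_x$ at the finitely many isolated points $x\in B(e,t)$. Then $\mu_t(e,\xi)$ is supported within $\kappa(t)$ of $\omega(e,t)$ for every $\omega\in\xi$. Extending equivariantly proves (b).

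Consider the maps $\rho\mu_t(e,\cdot):\partial G\to P$. If $\xi,\xi'$ have the same image, then by Lemma \ref{rho} their representatives satisfy $d(\omega(e,t),\omega'(e,t))\leq42\kappa(t)$. By (\ref{b1}), any limit of such pairs as $t\to\infty$ has $\xi=\xi'$. So the diameters of the fibres tend to $0$ uniformly, and $\dim\partial G\leq\dim P$ by the theorem on $\epsilon$-mappings. The countable sum theorem gives $\dim\Gb\leq\dim P$; see \cite{Eng} for both. \end{proof}

The next lemma says that a step towards a distant point $g$ also approaches the nearby points which are closer to $g$.

\begin{lemma}\label{busemann} Let $s=W/100$. If $d(c,a)\leq100W$ and $d(c,g)-d(a,g)\geq s$, then
\[d(\gamma_{c,g}(s),a)^2\leq d(c,a)^2-s^2+o(W^2),\]
uniformly in $g\in G$. \end{lemma}

\begin{proof} In a CAT(0) space, let $\sigma$ be the geodesic from $c$ to $g$, and put $R=d(c,g)$ and $R'=d(a,g)$. Suppose $R\geq s$. The CAT(0) inequality and $d(c,a)\geq|R-R'|$ give
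\begin{equation}\label{cosine}d(\sigma(s),a)^2\leq d(c,a)^2+s^2-\tfrac sR\big(d(c,a)^2+R^2-R'^2\big)\leq d(c,a)^2+s^2-2s(R-R').\end{equation}
If the lemma fails, take a sequence of counterexamples with $W\to\infty$ and pass to the cone with base points $c$ and scale $W$. If $d(c,g)/W$ has a finite limit, (\ref{cosine}) is already a contradiction.

Otherwise $\gamma_{c,g}$ and $\gamma_{a,g}$ converge to rays $\sigma$ from $c$ and $\sigma'$ from $a$. They are asymptotic, by (\ref{T}) applied at the shorter length. So their Busemann functions $b_\sigma,b_{\sigma'}$ differ by a constant \cite[II.8.20]{BH}. The triangle inequality through $g$ gives $d(c,\sigma'(t))\geq t+s$, whence $-b_\sigma(a)=b_{\sigma'}(c)\geq s$. Now apply (\ref{cosine}) with $\sigma(t)$ in place of $g$ and let $t\to\infty$. Since $R-R'\to-b_\sigma(a)$, we again have a contradiction. \end{proof}

\section{A Semiflow}\label{semiflow}

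The proof of the Farrell--Jones conjecture for CAT(0) groups uses motion along geodesics in a finite-dimensional space. Rough geodesics cannot play this role: they do not vary continuously, and a piece of one need not belong to the system. We build a substitute. A point is represented by a height function on $G$, and it moves by raising the heights just ahead of its centre and lowering the others.

For a finitely supported function $u\neq0$ and $g\in G$, put $\ell_g(u)=\max_{a\in\supp u}d(g,a)$.

\begin{proposition}\label{flow} There are constants $W,T_0$ and a contractible, locally finite, finite-dimensional polyhedron $Y$ of non-zero functions $G\to[0,1]$, with supports of diameter at most $60W$, on which $G$ acts properly and cocompactly. For each $\xi\in\Gb$ there is a semiflow $\Phi^\xi$ on $Y$, such that $\Phi^\xi_tu$ is continuous in $(t,u,\xi)$, $\ g\Phi^\xi_tu=\Phi^{g\xi}_t(gu)$, and
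\begin{enumerate}
\item[(a)] trajectories are $2$-Lipschitz for the supremum norm, and $\supp\Phi_t^\xi u$ meets $\supp u$ for $t\leq1/4$;
\item[(b)] $\ell_g(\Phi^g_{T_0}u)\leq(\ell_g(u)-W/5)_+$ for all $g\in G$.
\end{enumerate}
\end{proposition}

\begin{proof} Let $\epsilon=10^{-4}$, let $W$ be a large multiple of $4$, and let $n$ be the cardinality of a ball of radius $60W$.

\medskip

\noindent \textbf{The space.} For finitely supported non-zero $u:G\to[0,1]$ put
\[F_u(z)=\max_{a\in\supp u}\Big(d(z,a)^2-\frac{W^2}\epsilon(1-u(a))\Big).\]
Let $Y$, with the supremum metric, consist of those $u$ for which
\begin{enumerate}
\item[(Y1)] $\max u\geq1-\epsilon$;
\item[(Y2)] $\min F_u\leq W^2$;
\item[(Y3)] $d(a,b)\leq20W(3-u(a)-u(b))$ for all $a,b\in\supp u$.
\end{enumerate}
Once we fix a set containing the support, a point realizing (Y1) and a point realizing (Y2), these conditions are linear. So $Y$ is a locally finite union of compact convex polytopes of dimension at most $n$, and the action is proper and cocompact.

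Call $a$ \emph{high} for $u$ if $u(a)\geq1-3\epsilon$. By (Y2), a high point is within $2W$ of any minimizer $z_0$ of $F_u$. By (Y3), $\supp u$ lies within $41W$ of any high point.

\medskip

\noindent \textbf{The centre.} Put $w_u(z)=(\min F_u+10^{-5}W^2-F_u(z))_+$, and let $\bar w_u$ be its normalization to a probability measure. Its support is within $3W$ of every high point. By Lemma \ref{min}, it is in fact within $W/100$ of $z_0$.

The map $u\mapsto\bar w_u$ is locally Lipschitz on $Y$. Indeed, let $\|u-u'\|\leq\epsilon$ and let $u$ attain its maximum at $a_0$, which is then high for both functions. At a point $z\in B(a_0,3W)$, a term of $F_u(z)$ or $F_{u'}(z)$ with height at most $1/2$ is at most $(44^2-5000)W^2$, while the term of $a_0$ is at least $-2W^2$. So the maxima are attained at points of both supports, and $|F_u(z)-F_{u'}(z)|\leq W^2\|u-u'\|/\epsilon$. This ball contains the supports of $w_u$ and $w_{u'}$, and the assertion follows.

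\medskip

\noindent \textbf{The velocity.} For $u\in Y$ and $\xi\in\Gb$, define a probability measure and a number in $[0,1]$ by
\[\tau=\sum_c\bar w_u(c)\,\mu_{W/4}(c,\xi),\qquad\lambda=\frac{\max u-1+\epsilon}\epsilon.\]
For large $W$, $\supp\tau$ lies in $B(z_0,W/2)$, and hence within $3W$ of every high point. Put
\[V_a(u,\xi)=\tau(a)-\tau\{z:d(a,z)>10W\}-\lambda\qquad(a\in G).\]
Then $V$ is equivariant, continuous, and locally Lipschitz in $u$. Moreover $-2\leq V_a\leq1-\lambda$, and $V_a\leq-\lambda$ for $a\notin\supp\tau$. If $a$ is high, then $V_a\geq-\lambda$.

We claim that $u'=(u+hV(u,\xi))_+$ lies in $Y$ for $0<h\leq\epsilon$. The bounds on $V$ give
\[1-\epsilon=\max u-\epsilon\lambda\leq\max u'\leq\max u+\epsilon(1-\lambda)=1.\]
Heights increase only on $\supp\tau\subset B(z_0,W/2)$, so $F_{u'}(z_0)\leq W^2$.

For (Y3), let $a,b\in\supp u'$. We may assume $d(a,b)>20W$, so that at most one of the two points lies in $\supp\tau$. If neither does, both heights have not increased and there is nothing to prove. Let $a\in\supp\tau$. Then $b$ is farther than $10W$ from all of $\supp\tau$, so $V_b\leq-1$. Hence $b\in\supp u$ and $u'(a)+u'(b)\leq u(a)+u(b)$. It remains to see that the inequality in (Y3) holds for $u$ at $a,b$ even when $u(a)=0$. Passing through a point where $u$ is maximal, we get
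\[d(a,b)\leq3W+20W(2+\epsilon-u(b))\leq20W(3-u(b)).\]
This proves the claim.

\medskip

\noindent \textbf{The trajectories.} We solve $\dot u=V$ with reflection at height zero, by the usual Euler scheme. A \emph{trajectory} for $\xi$ is a $2$-Lipschitz curve $u(t)$ in $Y$ such that, for each $a$ and almost every $t$,
\[\dot u_a\geq V_a(u,\xi),\qquad\text{with equality if }u_a>0.\]
Here $u_a(t)$ is the height of $u(t)$ at $a$. A point of maximal height stays in the support for time $1/4$, both along a trajectory and along the iterates of $u\mapsto(u+hV)_+$. This gives (a), and confines the iterates to a compact subset of $Y$ for bounded times. By Arzel\`a--Ascoli, as $h\to0$ they subconverge to a curve in $Y$ with any prescribed initial point. It is a trajectory, because truncation only raises heights and does not occur near times when the limiting height is positive.

For two trajectories, $\frac d{dt}(u_a-u'_a)_+\leq|V_a(u,\xi)-V_a(u',\xi)|$ almost everywhere, since $u_a>u'_a$ forces $u_a>0$. Gronwall's inequality gives uniqueness, and so a semiflow $\Phi^\xi$. A limit of trajectories for $\xi_i\to\xi$ is a trajectory for $\xi$, so uniqueness also gives joint continuity.

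\medskip

\noindent \textbf{Old points disappear.} We claim that $\int\lambda\,dt\geq\epsilon$ over any time interval of length $2n$. Suppose not, and let $a_0$ have maximal height at the start. While $a_0$ is high we have $\dot u_{a_0}\geq-\lambda$, so it stays high throughout. Hence $\supp\tau$ stays in $B=B(a_0,3W)$, and $V_a=\tau(a)-\lambda$ for $a\in B$. The sum $\sum_{a\in B}u_a$ then grows by at least $2n-n\epsilon$. This is impossible, as the sum lies in $[0,n]$.

Put $T_0=2n/\epsilon$, so that $\int_0^{T_0}\lambda\,dt\geq1$. A point which lies outside $\supp\tau$ at all times in $[0,T_0]$ loses height at rate at least $\lambda$ until it reaches zero, and never gains height. So it has height zero at time $T_0$.

\medskip

\noindent \textbf{New points are closer to the target.} Let $\xi=g\in G$ and $c\in\supp w_u$. If $d(g,c)\geq\ell_g(u)+W/100$, then Lemma \ref{busemann} applies to every $a\in\supp u$ and gives
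\[F_u(\gamma_{c,g}(W/100))\leq F_u(c)-10^{-4}W^2+o(W^2)<\min F_u,\]
which is absurd. So $d(g,c)<\ell_g(u)+W/100$. If $d(g,c)\leq W/4$ then $\mu_{W/4}(c,g)=\delta_g$. Otherwise this measure is supported within $d(g,c)-W/4+C+\kappa(W/4)$ of $g$. For large $W$ we conclude that
\[d(g,z)\leq(\ell_g(u)-W/5)_+\qquad\text{for all }z\in\supp\tau.\]
Thus $\ell_g$ does not increase under the Euler steps, nor therefore along trajectories. With the previous paragraph this proves (b).

Finally, by (b) the semiflow $\Phi^e$ carries any compact subset of $Y$ into the interval of functions supported on $\{e\}$. So the polyhedron $Y$ is contractible. \end{proof}

\section{The Farrell--Jones Conjecture}\label{sectfj}

We follow the strategy of Bartels and L\"uck \cite{BL,BL2}, with $\Phi$ in place of the geodesic flow. We first state the results that we use. A \emph{$\mathcal{VC}$-cover} of a $G$-space is a $G$-invariant open cover whose members have virtually cyclic stabilizers, and are equal to or disjoint from each of their translates.

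\medskip

\noindent \textbf{Long covers} \cite[Theorem 1.1]{KR}. Let $\mathcal F$ be a finite-dimensional, second countable, locally compact metric space with a continuous action $\varphi$ of $\mathbb R$, commuting with a proper isometric action of $G$. For each $\alpha>0$ there is a $\mathcal{VC}$-cover of $\mathcal F$, of dimension at most $7\dim\mathcal F+7$, such that each set $\varphi_{[-\alpha,\alpha]}(p)$ lies in one of its members.

\medskip

\noindent \textbf{Strong transfer reducibility} \cite[\S\S2--3]{W}. Let $H_t$ be a deformation retraction of a $G$-space $Y$ onto $Z$, with $H_1=\mathrm{id}$, $H_0(Y)=Z$ and $H_tH_{t'}=H_{tt'}$. It defines a strong homotopy action of $G$ on $Z$ by
\[\Psi(g_k,t_k,\dots,g_1,t_1,g_0,x)=H_0\,g_kH_{t_k}\cdots g_1H_{t_1}\,g_0x.\]
Fix $k$ and a finite symmetric set $S\ni e$. Let $F_a$ be the set of these self-maps of $Z$ with all $g_i\in S$ and $g_k\cdots g_0=a$. Call $(g,x),(g',x')\in G\times Z$ \emph{adjacent} if $g'=ga^{-1}b$ and $f(x)=f'(x')$ for some $a,b\in S$, $f\in F_a$ and $f'\in F_b$. Let $S^m(g,x)$ be the set of points reached from $(g,x)$ in $m$ such steps. The group acts on $G\times Z$ through the first factor.

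Suppose there is $N$ such that, for all $S,k,m$, one can find such a $Z$ which is compact, contractible and controlled $N$-dominated, and a $\mathcal{VC}$-cover of $G\times Z$ of dimension at most $N$ in which each $S^m(g,x)$ lies in one member. Then $G$ is strongly transfer reducible. It satisfies the $K$- and $L$-theoretic Farrell--Jones conjectures with coefficients \cite{W,BL}, also with finite wreath products \cite{BLRR}; see \cite[Corollary 1.2]{KR}. A retract of a compact polyhedron of dimension at most $N$ is controlled $N$-dominated.

\begin{theorem}\label{fj} A group with a tame asymptotically CAT(0) metric is strongly transfer reducible over the virtually cyclic subgroups. Hence it satisfies the Farrell--Jones conjecture in the forms above. \end{theorem}

\begin{proof} Take $Y$ and $\Phi$ from Proposition \ref{flow}, and fix $S,k,m$.

\medskip

\noindent \textbf{The space $Z$.} Let $b(u)=\sum_a u(a)d(e,a)/\sum_a u(a)$. This function is continuous and proper, and $\ell_e-60W\leq b\leq\ell_e$. Put $T=400T_0$. By Proposition \ref{flow}(b), $b(\Phi^e_Tu)\leq b(u)-1$ whenever $b(u)\geq1$. Define
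\[\beta(u)=\frac1T\int_0^Tb(\Phi^e_tu)\,dt.\]
By Proposition \ref{flow}(a), $|\beta-b|\leq C_1$ for a constant $C_1$. So $|\beta(gu)-\beta(u)|\leq d(e,g)+2C_1$. Also $\beta$ decreases along $\Phi^e$ at rate at least $1/T$ while $\beta\geq C_1+1$.

For $R>C_1+1$ let $Z=\{\beta\leq R\}$. The time $\vartheta(u)$ at which $\Phi^e_tu$ first lies in $Z$ is continuous, and is at most $T(\beta(u)-R)_+$. Hence
\[H_t(u)=\Phi^e_{\min\{\vartheta(u),\,-\log t\}}u\]
is a deformation retraction of the required kind. The space $Z$ is compact and contractible, and is a retract of a compact subpolyhedron of $Y$.

\medskip

\noindent \textbf{Chains.} Let $f\in F_a$ be given by $g_0,\dots,g_k$, and put $h_i=g(g_i\cdots g_0)^{-1}$. By equivariance, $ga^{-1}f(x)$ is obtained from $gx$ by following $\Phi^{h_0},\dots,\Phi^{h_k}$ in turn. An arc of $\Phi^{h_i}$ starting at $v$ is followed for time at most $T(\beta(h_i^{-1}v)-R)_+$. The maps $H_t$ do not increase $\beta$, and each $g_i$ increases it by a bounded amount. So these times are bounded independently of $R$. For adjacent pairs, $ga^{-1}f(x)=g'b^{-1}f'(x')$.

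Hence there is $\alpha$, independent of $R$, with the following property. If $(g',x')\in S^m(g,x)$, then $d(g,g')\leq\alpha$, and $gx$ is joined to $g'x'$ by a chain of at most $\alpha$ arcs, of total duration at most $\alpha$. Each arc belongs to some $\Phi^h$ with $d(g,h)\leq\alpha$, and is traversed forwards or backwards.

By Proposition \ref{flow}(a), all the numbers $\beta(h^{-1}v)$ along the chain are within a constant $R_1$ of $\beta(x)$, again independent of $R$. Consequently,
\begin{equation}\label{interior}\text{if }\beta(x)\leq R-R_1,\text{ then }g'x'=gx\text{ for all }(g',x')\in S^m(g,x).\end{equation}

\medskip

\noindent \textbf{The flow space.} Let $\mathcal F\subset C(\mathbb R,Y)\times\Gb\times[-\infty,\infty)$ consist of the triples $(c,\xi,t_0)$ such that $c$ is constant before $t_0$, and $c(s+t)=\Phi^\xi_tc(s)$ for all real $s\geq t_0$ and $t\geq0$. Put $\varphi_t(c,\xi,t_0)=(c(\cdot+t),\xi,t_0-t)$.

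By Arzel\`a--Ascoli, $\mathcal F$ is locally compact, and the conditions that $c(0)$ lie in a compact set and that $t_0\leq0$ define a compact subset. The $G$-action is proper because $c(0)$ defines an equivariant map to $Y$. So $\mathcal F$ has an invariant metric \cite{Pa}. The closed subset $\{t_0=-\infty\}$ is an inverse limit of copies of $Y\times\Gb$, and its complement is homeomorphic to $Y\times\Gb\times\mathbb R$. By the inverse limit and sum theorems \cite{Eng}, $\mathcal F$ is finite-dimensional.

Let $\mathcal U$ be a long cover of $\mathcal F$ for the number $\alpha$. For $L>0$ define a continuous equivariant map $\iota_L:Y\times\Gb\to\mathcal F$ by
\[\iota_L(y,\xi)=\big(t\mapsto\Phi^\xi_{(t+L)_+}y,\ \xi,\ -L\big).\]
Let $E(y,\xi)$ be the set of $y'$ such that $\Phi^\xi_sy=\Phi^\xi_{s'}y'$ for some $s,s'\in[0,\alpha]$.

\medskip

\noindent \textbf{Claim 1.} \textit{For some $L$, every set $\iota_L(E(y,\xi)\times\{\xi\})$ lies in a member of $\mathcal U$.}

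Otherwise take counterexamples $(y_i,\xi_i)$ with $L_i\to\infty$. After translating and passing to a subsequence, $\iota_{L_i}(y_i,\xi_i)$ converges to a point $p$ with $t_0=-\infty$. Choose $U\in\mathcal U$ containing $\varphi_{[-\alpha,\alpha]}(p)$, and $y_i'\in E(y_i,\xi_i)$ with $\iota_{L_i}(y_i',\xi_i)\notin U$. From time $\alpha-L_i$ on, the path of $y_i'$ is the path of $y_i$ shifted by at most $\alpha$. So $\iota_{L_i}(y_i',\xi_i)$ subconverges to a point of $U$, a contradiction.

\medskip

Fix this $L$, and define the equivariant map $j:G\times Z\to\mathcal F$ by $j(g,x)=\iota_L(gx,g)$.

\medskip

\noindent \textbf{Claim 2.} \textit{For some $R$, the set $j(S^m(g,x))$ lies in a member of $\mathcal U$ whenever $\beta(x)>R-R_1$.}

Otherwise take counterexamples $(g_i,x_i)$ for values of $R$ tending to infinity. After translating and passing to a subsequence, $g_ix_i\to y\in Y$. Since $\beta(x_i)\to\infty$, we may also assume $g_i\to\xi\in\partial G$. Let $U$ be given by Claim 1 for $(y,\xi)$, and choose $(g_i',x_i')\in S^m(g_i,x_i)$ with $j(g_i',x_i')\notin U$.

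By Proposition \ref{compactify}(a), the points $g_i'$, and the targets $h$ of all arcs in the chains from $g_ix_i$ to $g_i'x_i'$, converge to $\xi$. So the chains subconverge to a chain of arcs of the single semiflow $\Phi^\xi$, of total duration at most $\alpha$, from $y$ to a point $y'$. Induction on the number of arcs shows that $y'\in E(y,\xi)$. Thus $j(g_i',x_i')$ subconverges to $\iota_L(y',\xi)\in U$, a contradiction.

\medskip

\noindent \textbf{The cover.} Fix this $R$. Normalizing heights maps $Y$ equivariantly to $P_{60W}$. Let $\mathcal V$ be the pull-back, under $(g,x)\mapsto gx$ and this map, of the cover by open vertex stars in the barycentric subdivision. Its members have finite stabilizers. Then $j^{-1}\mathcal U\cup\mathcal V$ is a $\mathcal{VC}$-cover of $G\times Z$ of dimension at most $7\dim\mathcal F+8+\dim P_{60W}$. This bound and $\dim Y$ do not depend on $S,k,m$. By (\ref{interior}) and Claim 2, every $S^m(g,x)$ lies in a member of the cover. \end{proof}

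\begin{corollary}\label{examples} The following groups satisfy the Farrell--Jones conjecture.
\begin{enumerate}
\item Groups acting geometrically on a geodesic space $X$ whose balls of radius $r$ are $f(r)$-CAT(0) in the sense of \cite{Kar}, where $f$ is non-decreasing and $\int_1^\infty f(r)r^{-2}dr<\infty$.
\item Colourable hierarchically hyperbolic groups.
\end{enumerate}
\end{corollary}

\begin{proof} In the first case $f(r)=o(r)$, so the metric from the introduction is asymptotically CAT(0) by \cite[Theorem A]{Kar}. Approximate geodesics of $X$ by orbit points. Cutting a quadrilateral into two triangles and comparing each with the plane gives the hypothesis of Lemma \ref{dini}, with $f(r)$ replaced by $2f(2r+C')+C'$ for a constant $C'$.

In the second case we use the metric $d^2$ of \cite[\S\S1.1--1.2]{DMS}. It is left invariant, quasi-isometric to a word metric and roughly geodesic, and its cones are CAT(0). Any six points embed in a CAT(0) space with uniformly bounded additive error. In a CAT(0) space, a point whose distances to the ends of a segment of length $s$ are within a bounded error of $\lambda s$ and $(1-\lambda)s$ is within $O(\sqrt s+1)$ of the corresponding point of the segment. Apply this to the points of two rough geodesics at times $0$, $\lambda s$ and $s$. The hypothesis of Lemma \ref{dini} holds with $f(r)=O(\sqrt r+1)$. \end{proof}

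\section{Remaining Questions}\label{questions}

Theorem B holds for the whole class, but Theorem C has an extra hypothesis. The statement one would like is the following, and we have not proved it.

\begin{question} Does every asymptotically CAT(0) group satisfy the Farrell--Jones conjecture? \end{question}

Tameness enters in Proposition \ref{compactify}, which gives a finite-dimensional space of directions, and in Lemma \ref{busemann}, which makes the semiflow approach its target at a definite speed. Theorem \ref{retract} supplies slowly varying directions without it. However, each change of scale in that proof may turn the direction slightly, and we have no bound on the sum of these turns. A positive answer to the next question would remove the difficulty.

\begin{question} Does every asymptotically CAT(0) group carry a tame asymptotically CAT(0) metric? \end{question}

\end{document}
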